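\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setenumerate{label=(\alph*), font=\normalfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbA}{{\mathbb{A}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

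\title[Parametrizations of cubics with pseudo-sections]{Unirational
parametrizations of cubic surfaces with rationally connected
pseudo-sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pseudo-section of a rational map $\bbA^n \dasharrow X$ is a subvariety of
$\bbA^n$ which dominates $X$ with rationally connected fibers.
We show that every smooth cubic hypersurface of dimension at least $2$ with
a rational point, over any field of characteristic $0$, has a
parametrization with a pseudo-section.
The same holds equivariantly whenever the cubic is $G$-unirational.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field $k$ is \emph{$k$-unirational} if it has a
\emph{parametrization}, by which we mean a dominant rational map
$\bbA^n \dasharrow X$ over $k$.
The basic examples are due to Segre, Manin \cite{Man} and Koll\'ar \cite{Kol}.

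\begin{thm}[Segre, Manin, Koll\'ar] \label{thm:SMK}
Let $X$ be a del Pezzo surface of degree $\ge 3$, or a smooth cubic
hypersurface of dimension $\ge 2$, over a field $k$ of characteristic $0$.
If $X$ has a $k$-point, then $X$ is $k$-unirational.
\end{thm}

This produces many points, but it says little about \emph{which} points are
produced.
Ideally the parametrization would have a rational section, so that it
reaches all points of a dense open set over all extensions of $k$.
In that case $X$ is called \emph{retract rational}.
This is too much to ask of a cubic surface: it fails when the Brauer group
has non-constant classes, or when the real locus is disconnected.
A weaker notion was introduced by Graber, Harris, Mazur and Starr
\cite{GHMS}, in order to characterize the families of complex varieties
which have a section over every curve.

\begin{defn}
A \emph{rationally connected fibration} is a dominant rational map whose
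generic fiber is geometrically integral and rationally connected.
A \emph{pseudo-section} of $\varphi : V \dasharrow X$ is a subvariety
$Y \subset V$, meeting the domain of $\varphi$, such that
$Y \dasharrow X$ is a rationally connected fibration.
\end{defn}

A generically finite map of degree greater than $1$ has no pseudo-section,
so the classical parametrizations do not have one.
Our main result is that better parametrizations always exist.

\begin{thm} \label{thm:main}
Let $X$ be a del Pezzo surface of degree $\ge 3$, or a smooth cubic
hypersurface of dimension $\ge 2$, over a field $k$ of characteristic $0$.
If $X$ has a $k$-point, then there is a parametrization
$\varphi : \bbA^n \dasharrow X$ with a pseudo-section defined over $k$.
\end{thm}

Two rational points are \emph{$R$-equivalent} if they are linked by a chain
of rational curves parametrized over the ground field.

\begin{cor} \label{cor:points}
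Let $X$ be a cubic hypersurface as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item There is a dense open set $X^\circ \subset X$ such that
$X^\circ(K) \subset \varphi(K^n)$ whenever $K \supset k$ is the function
field of a curve over an algebraically closed field.
For such $K$, all points of $X(K)$ are $R$-equivalent.
\item For an arbitrary field $K \supset k$, any two points of $X(K)$ become
$R$-equivalent over the function field of a rationally connected
$K$-variety.
\end{enumerate}
\end{cor}

Now suppose that a finite group $G$ acts on a complex variety $X$.
The action is \emph{$G$-unirational} if $X$ is equivariantly dominated by a
faithful linear representation.
Duncan \cite[Theorem~1.4]{Dun} showed that a del Pezzo surface of degree
$\ge 3$ is $G$-unirational exactly when all abelian subgroups of $G$ have
fixed points.
Since Theorem~\ref{thm:main} holds over arbitrary fields, the twisting
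method of \cite{DR} lets us strengthen the conclusion of his theorem.

\begin{thm} \label{thm:equiv}
Let $X$ be a complex del Pezzo surface of degree $\ge 3$, or a smooth
complex cubic hypersurface of dimension $\ge 2$, on which a finite group $G$
acts faithfully.  The following conditions are equivalent.
\begin{enumerate}
\item $X$ is $G$-unirational.
\item There are a faithful linear representation $V$ of $G$ and an
equivariant rational map $V \dasharrow X$ with a $G$-stable pseudo-section.
\end{enumerate}
\end{thm}

The geometric input is a construction of Alexeev and Schreieder
\cite[Section~4]{AS}.
In their proof of the Cassels--Swinnerton-Dyer conjecture for cubic
surfaces, they obtain a rational point from a point of degree $4$ by
thickening it to the base scheme of a net of quadrics.
We regard their construction as a rational map and study its fibers.

\begin{thm} \label{thm:fibration}
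Let $X$ be a smooth cubic surface over a field $k$ of characteristic $0$.
There is a rationally connected fibration
\[ w : \Sym^4 X \times \bbP^1 \dasharrow X \]
defined over $k$.
\end{thm}

\begin{remark}
Colliot-Th\'el\`ene and Sansuc \cite{CTS} asked whether a universal torsor
over a geometrically rational surface is rational when it has a rational
point.
Such a torsor would give a parametrization whose fibers are torsors under a
torus, so Theorem~\ref{thm:main} confirms a consequence of a positive answer
for cubic surfaces.
See \cite{TZ} for this question in degree $4$.
We do not settle it in degree $3$, and we prove nothing about del Pezzo
surfaces of degree $1$ or $2$.
\end{remark}

\begin{remark}
The last assertion of Corollary~\ref{cor:points}(a) is a case of
Question~10.11 of \cite{CT11}.
Earlier results on that question include those of Madore \cite{Mad} on
cubics of dimension $\ge 4$, Pirutka \cite{Pir} on rationally simply
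connected varieties, Tian \cite{Tia} on surfaces over $\bbC((t))$, and
Colliot-Th\'el\`ene \cite{CT15} on quartic del Pezzo surfaces.
\end{remark}

Section~\ref{sec:prelims} collects facts about rationally connected
varieties and $0$-cycles.
In Section~\ref{sec:construction}, we define $w$ and express it in terms of
symmetric determinantal representations of plane quartics.
In Section~\ref{sec:forms}, we show that its general fiber is dominated by a
log Fano moduli space of quadratic forms, which proves
Theorem~\ref{thm:fibration}.
In Section~\ref{sec:lifting}, we show that certain maps to $\Sym^4 X$ factor
through affine space.
The remaining statements are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}
\label{sec:prelims}

All fields have characteristic $0$, and a \emph{$k$-variety} is assumed to
be geometrically integral.
It is \emph{rationally connected} if a smooth projective model is rationally
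connected over $\bar k$.

\subsection{Rationally connected varieties}

We will use the following results.

\begin{thm}[\cite{GHS}, with \cite{KMM}] \label{thm:GHS}
A composition of rationally connected fibrations is a rationally connected
fibration.
Over the function field of a curve over an algebraically closed field, every
rationally connected variety has a Zariski-dense set of rational points.
\end{thm}

\begin{thm}[\cite{Zha,HM}] \label{thm:logFano}
If $(\cQ,\Delta)$ is a projective klt pair and $-(K_\cQ+\Delta)$ is ample,
then $\cQ$ is rationally connected.
\end{thm}

\subsection{Zero-cycles on surfaces}

\begin{prop} \label{prop:A0}
Let $X$ be a smooth projective geometrically rational surface over a field
$F_0$, and let $z$ be a $0$-cycle of degree $0$ on $X$.
Then $z$ is rationally equivalent to $0$ over the function field of some
rationally connected $F_0$-variety.
\end{prop}

\begin{proof}
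By repeatedly adjoining function fields of Weil restrictions of
Severi--Brauer varieties, one embeds $F_0$ in a field of cohomological
dimension $\le 1$ which is a directed union of function fields of rationally
connected $F_0$-varieties (see \cite{Duc} or \cite[Section~2]{CT11}).
Over a field of cohomological dimension $\le 1$, every $0$-cycle of degree
$0$ on $X$ is rationally equivalent to $0$ by \cite[Theorem~A]{CT83}.
The rational equivalence is defined over one of the fields in the union.
\end{proof}

We also need a moving lemma, for which we include a proof.
A \emph{transversal intersection} is a finite reduced subscheme which is the
scheme-theoretic intersection of two curves.

\begin{lem} \label{lem:moving}
On a smooth projective surface $X$ over a field $F$, every $0$-cycle
rationally equivalent to $0$ is an integral combination of transversal
intersections.
\end{lem}

\begin{proof}
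For a closed point of a smooth projective curve, there is a function with
reduced divisor which vanishes there and whose other zeros and poles avoid
any given finite set.
Hence the multiplicative group of the function field is generated by
functions with reduced divisor and no pole in a given finite set.

Let $\Lambda(X)$ be the group generated by divisors of functions on
\emph{smooth} curves $C \subset X$.
A function on $C$ with reduced divisor is the ratio of two sections of a
sufficiently ample bundle on $X$, both with simple zeros on $C$.
So it is enough to prove that $\Lambda(X)$ contains every cycle rationally
equivalent to $0$.
Any curve becomes smooth after blowing up closed points.
It therefore suffices to show $\sigma_*\Lambda(X') \subset \Lambda(X)$ when
$\sigma : X' \to X$ is the blowup of one closed point $P$.

Let $E \simeq \bbP^1_{F(P)}$ be the exceptional curve, let $g$ be a function
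on a smooth irreducible curve $C \subset X'$, and let $m$ be the degree of
$\cO(C)$ on this projective line.
We show that $\sigma_*\operatorname{div}(g) \in \Lambda(X)$ by induction on
$m$.
If $m \le 1$, then either $C=E$ or $\sigma$ embeds $C$, and the claim is
clear.

Let $m \ge 2$.
Call a function on $X'$ \emph{good} if all components of its divisor are
smooth and of degree $<m$ on $E$.
Choose a function $c$ whose divisor is $C$ plus a combination of $E$ and of
smooth curves disjoint from $E$.
If $f$ is good, then the divisors of the tame symbols of $\{f,c\}$ add up to
zero, so the claim holds for $f|_C$ by induction.
It remains to write $g$ as a product of restrictions of good functions.

We may assume that $g$ has reduced divisor and no pole on $E$.
We may also assume that $g$ does not vanish on the whole scheme $E \cap C$.
Indeed, if it does, we divide it by the pullback of a function with divisor
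$H_1-H_2$, where $H_1$ and $H_2$ are general very ample curves subject to
$P \in H_1$; this pullback is good.

Let $L = \sigma^*M(-(m-1)E)$ with $M$ sufficiently ample.
Then $L(-C) = \sigma^*M'(E)$ with $M'$ very ample, and $H^1(X',L(-C))=0$.
Let $\beta$ be a general section of $L|_C$ vanishing at the poles of $g$,
and let $\alpha = g\beta$.
Both have simple zeros, and neither vanishes on all of $E \cap C$.
Extend them to general sections of $L$.
The resulting curves do not contain $E$ and are smooth along $C$.
We are free to add the equation of $C+E$ times a section of $\sigma^*M'$, so
they are smooth at their finitely many points on $E \setminus C$, and smooth
away from $C \cup E$ by Bertini's theorem.
Thus $\alpha/\beta$ is a good function restricting to $g$.
\end{proof}

\section{A construction with four points}
\label{sec:construction}

Let $X$ be a smooth cubic surface over $k$ with hyperplane class $H$.
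Let $U \subset \Sym^4 X$ be the open set of reduced cycles $Z$ which span
$\bbP^3$ and satisfy $H^0(X,I_Z^2(2H))=0$.
It is non-empty by Lemma~\ref{lem:section} below.
For $Z \in U$, the map
\[ H^0(X,2H) \longrightarrow H^0\bigl((\cO_X/I_Z^2)(2H)\bigr) \]
is an injection of a space of dimension $10$ into one of dimension $12$.
The non-zero linear functionals $\xi$ on the cokernel, up to scalars, form a
$\bbP^1$-bundle $W \to U$.
It comes from a vector bundle, so $W$ is birational to
$\Sym^4 X \times \bbP^1$.
To a point $(Z,\xi)$ of $W$ we attach the space of quadrics
\[ N_\xi = \{ Q \in H^0(X,2H) : \xi(aQ)=0 \textrm{ for all }
a \in \cO_X/I_Z^2 \} . \]

\begin{prop} \label{prop:w}
For a general geometric point $(Z,\xi)$ of $W$, the space $N_\xi$ has a
basis $Q_1,Q_2,Q_3$, and one of the following holds.
\begin{enumerate}
\item The common zeros of the $Q_j$ on $X$ are $Z$ and one further point
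$x$.
\item The common zeros of the $Q_j$ on $X$ are the points of $Z$.
Up to a scalar there is a unique relation $\sum \ell_jQ_j=0$ on $X$ with
$\ell_j$ linear, and the $\ell_j$ have a single common zero $x$ on $X$.
\end{enumerate}
The rule $(Z,\xi) \mapsto x$ is a dominant rational map
$w : W \dasharrow X$ defined over $k$.
\end{prop}

The two cases correspond to those in \cite[Section~4]{AS}.
We prove the proposition by computing $x$ in a plane model of $X$, which
will also give us access to the fibers.
The matrices below come from the classical theory of contact curves of a
plane quartic; see \cite{Bea}.

For the rest of this section and all of the next we work over $\bar k$.
Write $X$ as the blowup of $\bbP^2$ in a set $P$ of six points.
They are in \emph{general position}: no three lie on a line and no six on a
conic.
Fix vectors $p_1,\ldots,p_6$ representing them, and let $y=(y_1,y_2,y_3)$ be
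the coordinates.
Sections of $H$ are cubics through $P$, and sections of $2H$ are sextics
singular along $P$.

\subsection{Bordered symmetric matrices}

Let $\cA$ be the set of pairs $(A,v)$, where $A$ is a symmetric
$4 \times 4$ matrix of linear forms in $y$ and $v$ is a column of four linear
forms, such that:
\begin{enumerate}[label=(\roman*)]
\item the maximal minors of the $4 \times 5$ matrix $(A\,|\,v)$ generate the
ideal sheaf $I$ of ten distinct points $P \sqcup Z$;
\item no sextic is singular at all ten points;
\item the quartic $\Gamma = \det A$ is smooth at each $p_i$.
\end{enumerate}
By the Hilbert--Burch theorem, ten points have a resolution
\begin{equation} \label{eq:HB}
0 \to \cO(-5)^4 \to \cO(-4)^5 \to I \to 0
\end{equation}
if and only if they do not lie on a cubic, and then $I$ is generated by the
maximal minors.
Thus (i) and (ii) give a morphism $\cA \to U$.

\begin{lem} \label{lem:irreducible}
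The morphism $\cA \to U$ is smooth and its non-empty fibers are irreducible.
\end{lem}

\begin{proof}
Let $\cM$ be the set of all $4\times5$ matrices $M$ of linear forms
satisfying (i) and (ii).
By uniqueness of \eqref{eq:HB}, it is a bundle over an open subset of $U$
whose fibers are homogeneous under $\GL_4 \times \GL_5$.
The symmetric square of \eqref{eq:HB} is a resolution
\[ 0 \to \cO(-4)^6 \to \cO(-3)^{20} \to \cO(-2)^{15} \to I^2(6) \to 0 . \]
Hence (ii) says that $H^2(\cO(-4))^6 \to H^2(\cO(-3))^{20}$ is injective.
Its transpose is the map $j \mapsto Mj-(Mj)^T$ from constant $5 \times 4$
matrices to skew matrices of linear forms.
So the matrices $j$ with $Mj$ symmetric form a vector bundle of rank $2$
over $\cM$.
The pairs $(M,g) \in \cM \times \GL_5$ with $Mg \in \cA$ therefore form an
open subset of a vector bundle over $\cM$.
This set of pairs is isomorphic to $\cA \times \GL_5$.
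\end{proof}

For $(A,v) \in \cA$, the matrix $A(p_i)$ has rank $3$ and its image contains
$v(p_i)$.
So there is a unique scalar $c_i$ for which
\begin{equation} \label{eq:Si}
S_i = \begin{pmatrix} A(p_i) & v(p_i) \\ v(p_i)^T & c_i \end{pmatrix}
\end{equation}
has rank $3$.
Let $\Theta$ be the $3$-dimensional quotient of $\bar k^6$ by the vectors
$(\lambda(p_1),\ldots,\lambda(p_6))$, where $\lambda$ is a linear form.
The class of $(c_1,\ldots,c_6)$ defines a morphism $c : \cA \to \Theta$.

\begin{lem} \label{lem:section}
The variety $\cA$ is non-empty, and $c$ has a rational section.
Consequently, the general fiber of $c$ is irreducible.
\end{lem}

\begin{proof}
Take $p_1,p_2,p_3$ to be the coordinate vectors.
Fix a basis $b_1,b_2,b_3$ of $\bar k^3$ with sum $(0,0,1)^T$.
For $a=(a_1,a_2,a_3)$ with non-zero entries, write
\[ \sum_{j=1}^3 \frac{y_j}{a_j}\, b_jb_j^T =
\begin{pmatrix} A_a & v_a \\ v_a^T & \lambda_a \end{pmatrix} \]
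with $A_a$ of size $2 \times 2$, and put $s_a = \sum a_j/y_j$.
Inverting this matrix shows that the maximal minors of $(A_a\,|\,v_a)$ span
$\langle y_2y_3,y_1y_3,y_1y_2 \rangle$, that $\det A_a$ defines the smooth
conic $y_1y_2y_3s_a=0$, and that
\[ v_a^TA_a^{-1}v_a = \lambda_a - 1/s_a . \]
Let $(A',v')$ be a fixed general pair obtained in the same way from
$p_4,p_5,p_6$.
Let $A = A_a \oplus A'$, and let $v$ be the column formed by $v_a$ and $v'$.

For general $a$, conditions (i) and (iii) hold, with $Z$ the intersection of
the two conics.
A sextic singular at all ten points meets each conic with multiplicity at
least $14$, so it contains both.
The residual conic would pass through $P$, which is impossible.
Thus $(A,v) \in \cA$.

The scalars $c_i$ are sums of contributions from the two blocks.
The first block contributes $\lambda_a(p_i)$ for $i \le 3$ and
$\lambda_a(p_i)-1/s_a(p_i)$ for $i \ge 4$.
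Hence
\begin{equation} \label{eq:c}
c(A,v) = c' - \Bigl(0,0,0,\frac1{s_a(p_4)},\frac1{s_a(p_5)},
\frac1{s_a(p_6)}\Bigr)
\end{equation}
in $\Theta$, where $c' \ne 0$ is independent of $a$.
The three linear forms $a \mapsto s_a(p_i)$ are independent, because $P$ is
not on a conic.
So $a \mapsto c(A,v)$ is birational, which gives the section.
The generic fiber of $c$ is smooth and connected by
Lemma~\ref{lem:irreducible}, and it has a rational point, so it is
geometrically irreducible.
\end{proof}

\subsection{The seventh point}

Given $(c_1,\ldots,c_6)$, there is a unique triple of conics
$\kappa=(\kappa_1,\kappa_2,\kappa_3)$ with $\kappa(p_i)=c_ip_i$ for all $i$.
The cross product $\ell = y \times \kappa$ is a triple of cubics through
$P$.
It vanishes identically if and only if $\kappa=\lambda y$ for a linear form
$\lambda$.
So $c \mapsto \ell$ is an injective linear map on $\Theta$.

\begin{lem} \label{lem:seventh}
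For general $c \in \Theta$, the entries of $\ell$ generate the ideal of $P$
and one further point $x$.
The map $\psi : \bbP(\Theta) \dasharrow X$ given by $[c] \mapsto x$ is
birational.
\end{lem}

\begin{proof}
Let $x$ be a general point.
The ideal of the seven points $P \cup \{x\}$ is generated by the maximal
minors of a $2 \times 3$ matrix with one linear row and one quadratic row.
Since no six of the points are on a conic, the linear row has independent
entries, and we may take it to be $y$.
The quadratic row $\kappa$ then satisfies $\kappa(p_i)=c_ip_i$ for some
$c_i$.
So every general $x$ arises from some $c$.
The cubics through the seven points have only one linear syzygy, so $x$
determines $\ell$, and hence $c$, up to a scalar.
As $\bbP(\Theta)$ is a surface, the lemma follows.
\end{proof}

\subsection{Comparison of the two constructions}

For $(A,v) \in \cA$, consider the quintic $\Phi = v^T\adj(A)v$.
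For any linear form $\lambda$ we have
\begin{equation} \label{eq:border}
\det \begin{pmatrix} A & v \\ v^T & \lambda \end{pmatrix}
= \lambda\Gamma-\Phi .
\end{equation}
Choosing $\lambda$ with $\lambda(p_i)=c_i$ makes this matrix have corank $2$
at $p_i$, so
\begin{equation} \label{eq:dPhi}
d\Phi(p_i) = c_i\, d\Gamma(p_i) .
\end{equation}

Let $(F_{ab})$ be the adjugate of the matrix in \eqref{eq:border} with
$\lambda=0$.
The $F_{a5}$ generate $I$, and $F_{55}=\Gamma$.
By Jacobi's identity, $F_{a5}F_{b5}-F_{55}F_{ab}$ is divisible by $\Phi$.
Therefore
\[ I^2 \subset (\Gamma,\Phi) \subset I . \]
Let $\Sigma$ be the complete intersection $\Gamma=\Phi=0$.
It has length $20$ and is supported at the ten points.
The square of a maximal ideal is not generated by two elements, so $\Sigma$
has length at most $2$, and hence exactly $2$, at each point.

The sum of the Grothendieck residues with denominator $(\Gamma,\Phi)$ is a
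functional on $H^0(\cO_\Sigma(6))$.
It generates the dual of this module, and by the residue theorem it vanishes
on all sextics.
A sextic singular along $P$ vanishes on the part of $\Sigma$ supported on
$P$.
So the sum of the residues over $Z$ alone is a non-zero functional $\xi$
vanishing on $H^0(X,2H)$.
This defines a morphism
\[ \pi : \cA \to W, \qquad (A,v) \mapsto (Z,\xi) . \]
It depends only on $\Sigma$, so it is invariant under the substitutions
\begin{equation} \label{eq:group}
(A,v) \mapsto \bigl(gAg^T,\ g(tv+Au)\bigr), \qquad
g \in \GL_4,\ u \in \bar k^4,\ t \in \bar k^\times .
\end{equation}

\begin{lem} \label{lem:compare}
For general $(A,v) \in \cA$, the point $\pi(A,v)$ satisfies (a) or (b) of
Proposition~\ref{prop:w}, with $x=\psi([c(A,v)])$.
Moreover, $\pi$ is dominant.
\end{lem}

\begin{proof}
The space $N_\xi$ consists of the sextics in $(\Gamma,\Phi)$ which are
singular along $P$.
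By \eqref{eq:dPhi}, it has the basis
\[ Q_j = y_j\Phi-\kappa_j\Gamma, \qquad j=1,2,3 . \]
Let $x=\psi([c])$.
In general $x \notin Z$, since along the section of Lemma~\ref{lem:section}
the point $x$ is general while $Z$ stays on a fixed conic.

Away from $P \cup \{x\}$ the vectors $y$ and $\kappa$ are independent, so
the common zeros of the $Q_j$ there are the points of $Z$.
Let $\mathfrak m$ be the maximal ideal at $p_i$, and suppose
$y_3(p_i) \ne 0$.
The combinations $y_jQ_3-y_3Q_j$ generate $\mathfrak m\Gamma$ by
Lemma~\ref{lem:seventh}, while $Q_3 \in \mathfrak m^2$ vanishes to order
exactly $2$ on the curve $\Gamma=0$.
So the $Q_j$ generate $\mathfrak m^2$, and have no common zero on the
exceptional curves of $X$.
If they vanish at $x$, we are in case (a).

Suppose that they do not all vanish at $x$.
We have the relation $\ell \cdot Q=0$, and $x$ is the only common zero of
the $\ell_j$ on $X$.
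Any linear relation $\ell' \cdot Q=0$ on $X$ gives $\ell' \cdot y=\mu\Gamma$
and $\ell' \cdot \kappa=\mu\Phi$ for a constant $\mu$.
At $x$ we have $\kappa=\nu y$ for a scalar $\nu$.
There $\mu(\Phi-\nu\Gamma)=0$, while $Q=(\Phi-\nu\Gamma)y \ne 0$.
So $\mu=0$ and $\ell'$ is a constant multiple of $y \times \kappa$.
This is case (b).

In particular, $[c]$ is generically determined by $\pi(A,v)$.
By Lemma~\ref{lem:irreducible}, $\cA$ dominates $U$ with irreducible fibers.
If $\pi$ were not dominant, then $\xi$, and hence $[c]$, would be constant
on the general such fiber.
By smoothness of $\cA \to U$, the same would hold on every fiber wherever
$c \ne 0$.
But multiplying $a$ by a scalar in Lemma~\ref{lem:section} leaves $Z$ fixed
and, by \eqref{eq:c}, moves $[c]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:w}]
By Lemma~\ref{lem:compare}, the rule applies to a general point of $W$, and
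the dominant map $\psi \circ [c]$ is constant on the general fibers of
$\pi$.
So there is a rational map $w$ over $\bar k$ with
\begin{equation} \label{eq:square}
w \circ \pi = \psi \circ [c] .
\end{equation}
The rule in Proposition~\ref{prop:w} makes no reference to the plane model,
so $w$ commutes with the Galois action and is defined over $k$.
\end{proof}

\section{Seven quadratic forms}
\label{sec:forms}

Let $q_1,\ldots,q_6 \in \Theta$ be the images of the standard basis vectors.
They form the Gale transform of $P$, so they are in general position (see
\cite{EP}).
Choose $q_7 \in \Theta$ so that $q_1,\ldots,q_7$ are in general position.

Let $E=\bar k^5$.
We regard a quadratic form on $E$ as a symmetric map $E \to E^*$, and write
$D_r$ for the variety of forms of rank $\le r$.
Put
\[ \cS = \Bigl\{ (S_1,\ldots,S_7) \in D_3^6 \times D_1 :
\sum_{i=1}^7 q_i \otimes S_i = 0 \Bigr\} , \]
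and let $\cS^{ss}$ be the open subset of points which are semistable for
$\SL(E)$.

\begin{prop} \label{prop:Fano}
There is a geometric quotient $\cQ = \cS^{ss}/\GL(E)$, and every irreducible
component of $\cQ$ is rationally connected.
\end{prop}

Fix a point of $\cS^{ss}$.
For a subspace $E' \subset E$, write $S(E')=\sum_i S_i(E')$.
The only consequence of semistability that we need is
\begin{equation} \label{eq:expand}
\dim S(E') \ge \dim E' .
\end{equation}
To see this, let $E''=S(E')^\perp$, and choose a basis of $E$ containing
bases of $E'$ and $E''$.
Give a basis vector weight $1$, $0$ or $-1$ according as it lies in both,
one or neither of these subspaces.
Then $S_i(e,e')=0$ whenever the weights of $e$ and $e'$ have positive sum.
If \eqref{eq:expand} fails, the average weight is positive, and subtracting
it gives a destabilizing one-parameter subgroup.

\begin{lem} \label{lem:transversal}
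Let $B$ be a linear map from $\Theta$ to the space of symmetric maps
$E^* \to E$.
If $S_iB(q_i)=0$ for all $i$, then $B=0$.
\end{lem}

\begin{proof}
Suppose $B \ne 0$.
Let $E' \subset E$ be the span of the images of all the $B(q)$, and let
$n=\dim E'$.
We regard $B$ as a symmetric $n \times n$ matrix of linear forms on the
plane $\bbP(\Theta)$; it kills no non-zero constant vector.
Put
\[ \cK = \Bigl\{ (w_i) \in (E'^*)^7 : B(q_i)w_i=0,\
\sum q_i \otimes w_i=0 \Bigr\} . \]
The map $e \mapsto (S_i(e)|_{E'})_i$ sends $E$ into $\cK$ and has kernel
$S(E')^\perp$.
So \eqref{eq:expand} gives
\begin{equation} \label{eq:K}
\dim \cK \ge n .
\end{equation}
Any three of the $q_i$ are independent, so a vector killed by four of the
$S_i$ is killed by all of them.
By \eqref{eq:expand} again,
\begin{equation} \label{eq:four}
\textrm{no non-zero vector lies in the images of four of the } B(q_i) .
\end{equation}

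\emph{Case 1: $\det B \ne 0$.}
Let $N=\bigoplus_i \coker B(q_i)$.
The corank of $B(q_i)$ is at most the multiplicity of the curve $\det B=0$
at $q_i$.
The blowup of the seven points has ample anticanonical class, so
$\dim N<3n$.

Let $M_j \subset N$ be the image, under evaluation at the $q_i$, of the
$E'$-valued forms of degree $j$.
The annihilator of $M_1$ is $\cK$.
The values of conics at the $q_i$ satisfy a single linear relation, and all
its coefficients $\gamma_i$ are non-zero.
So an element of the annihilator of $M_2$ has the form $(\gamma_iw)$ with
$B(q_i)w=0$ for all $i$, which forces $w=0$.
Thus $M_2=N$.

The graded module $M=\bigoplus M_j$ is a quotient of the cokernel of $B$.
Let $\lambda,\mu$ be general linear forms.
Then $\lambda$ acts injectively on $M$, so $h_j=\dim M_j-\dim M_{j-1}$ is
the Hilbert function of $M/\lambda M$.
As $B$ is invertible at the point $\lambda=\mu=0$, the module
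$M/(\lambda,\mu)M$ is concentrated in degree $0$.
Hence $n \ge h_0 \ge h_1 \ge h_2$.
But $h_2=\dim\cK \ge n$, so $\dim N=h_0+h_1+h_2=3n$, a contradiction.

\emph{Case 2: $B$ has generic rank $\rho<n$.}
Let $\cI \subset E' \otimes \cO$ be the saturation of the image of
$E'^* \otimes \cO(-1)$.
It is a vector bundle of rank $\rho$, with determinant $\cO(-e)$, say.
We have $e \ge 1$, since $\cI$ is not constant.
By symmetry, $B$ factors as
\[ E'^* \otimes \cO \longrightarrow \cI^*
\overset{\beta}{\longrightarrow} \cI(1) \longrightarrow E' \otimes \cO(1) \]
with $\beta$ symmetric and injective.
Taking determinants gives $2e \le \rho \le 4$.

Suppose $e=2$.
Then $\rho=4$, $n=5$ and $\beta$ is an isomorphism.
The bundle $\cI$ is the kernel of a map $E' \otimes \cO \to \cO(2)$, given
by a system of conics with finite base locus.
This system is not a pencil, since $\cI=\cO^3 \oplus \cO(-2)$ admits no
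injection $\cI^* \to \cI(1)$.
So its base locus contains at most three of the $q_i$, and $B(q_i)$ has
corank $1$ for four indices $i$.
An element of $\cK$ is determined by those four components.
Thus $\dim\cK \le 4$, contradicting \eqref{eq:K}.

Suppose $e=1$.
The Pl\"ucker coordinates of $\cI$ are linear, so they map the plane onto a
line or a plane in the Grassmannian.
The subspaces in such a linear family either contain a fixed subspace of
dimension $\rho-1$, or lie in a fixed subspace of dimension $\rho+1$.
So there is a subspace $E_0 \subset E'$ for which one of the following
holds.
\begin{itemize}
\item $\cI=(E_0 \otimes \cO) \oplus \cO(-1)$, and the map
$\cO(-1) \to (E'/E_0) \otimes \cO$ vanishes at no more than one point.
Then $\beta$ maps the summand $\cO(1)$ of $\cI^*$ into
$E_0 \otimes \cO(1)$, by a non-zero constant vector.
That vector lies in the image of $B(q)$ at all but at most one point $q$.
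\item $\cI=(E_0 \otimes \cO) \oplus \Omega(1)$, and $\dim E_0=n-3 \le 2$.
Since $H^0(\Sym^2\Omega \otimes \cO(3))=0$, the map $\beta$ embeds the
summand $T(-1)$ of $\cI^*$ in $E_0 \otimes \cO(1)$.
So $\dim E_0=2$, and this embedding is an isomorphism away from a line.
Thus $E_0$ lies in the image of $B(q)$ for all $q$ off that line.
\end{itemize}
Both possibilities contradict \eqref{eq:four}.
\end{proof}

\begin{lem} \label{lem:stabilizer}
Every point of $\cS^{ss}$ has finite stabilizer in $\GL(E)$.
\end{lem}

\begin{proof}
Otherwise there is a non-zero endomorphism $b$ of $E$ such that all the maps
$\omega_i=S_ib$ are skew.
They have rank $\le 2$, and $\omega_7=0$.
The relation $\sum_{i \le 6} q_i \otimes \omega_i=0$ says that
$\omega_i=\omega(p_i)$ for a skew matrix $\omega$ of linear forms.
Its $4 \times 4$ Pfaffians are conics through $P$, so they vanish.
Hence the span $\Omega$ of the $\omega_i$ consists of decomposable
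$2$-forms.

Let $E_1=b(E)$ and $J=S(E_1)$, so that $J \subset E^*$ is the smallest
subspace with $\Omega \subset \Lambda^2J$.
The $S_i$ have no common kernel, so $\ker b=J^\perp$ and $\dim J=\dim E_1$.
A non-zero linear space of decomposable $2$-forms is of one of three types.

Suppose $\dim\Omega \ge 2$ and all its members have a common factor $w$.
Then $\dim J \ge 3$, so $E'=b(w^\perp)$ has dimension at least $2$.
But $S(E') \subset \langle w \rangle$, contradicting \eqref{eq:expand}.

Suppose $\dim\Omega=1$, so that $\dim J=2$.
A line contains at most two points of $P$, so after renumbering
$\omega_1,\ldots,\omega_4$ are non-zero.
For these indices, $S_i$ maps $E_1$ isomorphically onto $J$.
The induced maps $\bar S_i : E/E_1 \to E^*/J$ between $3$-dimensional spaces
therefore have rank $\le 1$ for $i=1,2,3,4,7$.
Write them as $\alpha_i \otimes \beta_i$.
A linear form vanishing at $q_5$ and $q_6$ gives a linear relation among
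these five tensors with non-zero coefficients.
By Sylvester's rank inequality,
\[ \dim\langle\alpha_i\rangle+\dim\langle\beta_i\rangle \le 5 . \]
Since $\bar S_5$ and $\bar S_6$ are linear combinations of the other five
maps, either all the $\bar S_i$ have a common kernel vector, or their images
lie in a proper subspace.
Taking preimages in $E$, both contradict \eqref{eq:expand}.

Finally, suppose $\Omega=\Lambda^2J$ with $\dim J=3$.
Then $\dim S(E')>\dim E'$ for every non-zero proper subspace
$E' \subset E_1$.
Take $E'=E_1 \cap \ker b$, which has dimension at most $2$.
As $S_i(E_1,\ker b)=0$, the space $S(E')$ annihilates $E_1+\ker b$, so
$\dim S(E') \le \dim E'$.
Thus $E'=0$, and $b$ restricts to an automorphism of $E_1$, with inverse
$a$.
Now $\omega(a\,\cdot,\cdot)$ is symmetric for every skew form $\omega$ on
$E_1$.
This says that $a \in \mathfrak{gl}(E_1)$ acts trivially on
$\Lambda^2E_1^*$, which is impossible since that representation of
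$\mathfrak{gl}_3$ is faithful.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Fano}]
By Lemma~\ref{lem:stabilizer}, all semistable points are stable, so $\cQ$
exists and is projective.

The variety $D_r$ is the quotient of the space of $5 \times r$ matrices by
$\mathrm{O}(r)$.
For $r=1,3$, the quotient by $\mathrm{SO}(r)$ is factorial and has rational
singularities \cite{Bou}, so it is canonical.
It is a double cover of $D_r$, \'etale over the locus of rank $r$, whose
complement has codimension $\ge 2$.
Hence $D=D_3^6 \times D_1$ is klt.

Consider the linear map $(S_i) \mapsto \sum q_i \otimes S_i$.
A functional $B$ on its target annihilates the image of the tangent space to
the $\GL(E)^7$-orbit of $(S_i)$ exactly when $S_iB(q_i)=0$ for all $i$.
By Lemma~\ref{lem:transversal}, this map is a submersion on that orbit at
every point of $\cS^{ss}$.
Therefore the action map
\[ \GL(E)^7 \times \cS^{ss} \to D \]
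is smooth.
It follows that $\cS^{ss}$ is normal and klt, and that outside codimension
$2$ it is cut out transversally in the smooth locus of $D$.

We compute the canonical class.
Say that a function or volume form has \emph{weight} $m$ if the substitution
$S \mapsto gSg^T$ multiplies it by $(\det g)^m$.
The functions of positive weight are the sections of powers of the ample
class on $\cQ$.
The standard volume form on $5 \times r$ matrices has weight $r$, so its
square induces a generator of $2K_{D_r}$ of weight $2r$.
The standard volume form on symmetric $5 \times 5$ matrices has weight $6$.
By adjunction, $2K_{\cS^{ss}}$ has a generator of weight
\[ 2\,(6 \cdot 3+1-3 \cdot 6) = 2 . \]
Since this is positive and $\GL(E)$ is unimodular, the anticanonical class
of the quotient stack $[\cS^{ss}/\GL(E)]$ is the pullback of an ample
$\mathbb{Q}$-divisor on $\cQ$.

By Luna's slice theorem, $\cQ$ is \'etale locally the quotient of a klt
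variety by a finite group.
Let $\Delta$ be the branch divisor of these quotients, with the usual
coefficients $1-1/e$.
Then $(\cQ,\Delta)$ is klt and $-(K_\cQ+\Delta)$ is ample.
We conclude by Theorem~\ref{thm:logFano}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibration}]
Let $c_0 \in \Theta$ be general, and let $\cA_0$ be the fiber of $c$ over
it, which is irreducible by Lemma~\ref{lem:section}.
Replacing $v$ by $tv$ multiplies $c$ by $t^2$ and does not change $\pi$.
So \eqref{eq:square} and Lemmas~\ref{lem:seventh} and~\ref{lem:compare} show
that $\pi(\cA_0)$ is dense in a general fiber of $w$.

Take $q_7=-c_0$.
To $(A,v) \in \cA_0$ attach the matrices $S_1,\ldots,S_6$ of \eqref{eq:Si},
together with $S_7=\operatorname{diag}(0,0,0,0,1)$.
By the definition of $\Theta$, this is a point of $\cS$.
It is semistable, since by \eqref{eq:border} some linear combination of the
$S_i$ has non-zero determinant.
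Conversely, for any point of $\cS$ with this $S_7$, the entries of
$S_1,\ldots,S_6$ other than the last diagonal one are the values of a unique
pair $(A,v)$, and $(A\,|\,v)$ drops rank along $P$.
Conditions (i)--(iii) are open among such pairs.
Thus $\cA_0$ is identified with an open subset of the locus in $\cS^{ss}$
where $S_7=\operatorname{diag}(0,0,0,0,1)$.

The forms of rank $1$ make up a single orbit, so $\GL(E)\cdot\cA_0$ is an
irreducible open subset of $\cS^{ss}$.
The stabilizer of $S_7$ acts on $\cA_0$ by substitutions of the form
\eqref{eq:group}.
So $\pi$ descends to a dominant rational map from a component of $\cQ$ to
the general fiber of $w$.
By Proposition~\ref{prop:Fano}, that fiber is rationally connected.
\end{proof}

\section{Lifting cycles of degree $4$}
\label{sec:lifting}

In this section, $X$ is a smooth cubic surface over $k$ with a $k$-point.
By Theorem~\ref{thm:SMK}, the set $X(k)$ is Zariski-dense.
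Let $R$ be a noetherian local $k$-algebra whose residue field $F$ is the
function field of a $k$-variety.
We identify finite reduced subschemes of $X_F$ with \emph{reduced cycles}.
Such a cycle \emph{lifts} if it is the closed fiber of a closed subscheme of
$X_R$ which is finite and \'etale over $R$.

\begin{prop} \label{prop:lift}
Let $Z$ be an $F$-point of $\Sym^4X$ lying over the generic point.
If $Z$ is rationally equivalent on $X_F$ to a cycle defined over $k$, then
$Z$ lifts.
\end{prop}

The proof moves cycles in linear series on curves, following the method of
Coray \cite{Cor}.

Reduced cycles defined over $k$ lift, and so do disjoint unions of cycles
which lift.
Since $k$ is algebraically closed in $F$ and $X(k) \ne \emptyset$, every
line bundle on $X_F$ comes from $X$.
Hence every curve on $X_F$ extends to $X_R$, and transversal intersections
lift.

\begin{lem} \label{lem:subtract}
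Let $X'$ be $X$ or its blowup at a $k$-point, and let $L$ be a line bundle
on $X'$.
Let $C \in |L_F|$ be smooth and geometrically integral, and let $T,D$ be
disjoint reduced divisors on $C$, away from the exceptional curve.
Assume that
\begin{enumerate}
\item $\cO_C(T)$ and $L|_C(-T-2D)$ are non-special, and
\item $\cO_C(T+D)$ has no base points.
\end{enumerate}
If $T+D$ and $D$ lift, then $T$ lifts.
\end{lem}

\begin{proof}
The map $H^0(X'_F,L) \to H^0(C,L|_C)$ is surjective, because
$H^1(\cO_{X'})=0$.
Suppose a reduced divisor $B$ on $C$ lifts and $L|_C(-B)$ is non-special.
Then $B$ imposes independent conditions on $|L|$.
By Nakayama's lemma, $C$ extends to a curve over $R$, necessarily smooth,
which contains any given lift of $B$.
Also, if a line bundle on such a curve is non-special on $C$, then all its
sections on $C$ extend.

Apply this to $B=T+D$.
We find that a general member $B'$ of $|T+D|$ lifts; by (b), it is reduced
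and disjoint from $D$.
Now apply it to $B=B'+D \sim T+2D$, using the union of lifts of $B'$ and of
$D$.
On the resulting curve over $R$, the bundle $\cO_C(B'-D) \simeq \cO_C(T)$
extends.
It is non-special, so the section defining $T$ extends too.
\end{proof}

A smooth member of $|aH|$ has genus $g_a=3a(a-1)/2+1$.
We have $g_{a+1}=g_a+3a$ and $\dim|aH|=g_a+3a-1$, and $aH$ has degree
$2g_a-2+3a$ on such a curve.
On a curve of genus $g$, a general line bundle is non-special if its degree
is at least $g-1$, and has no base points if its degree is at least $g+1$.

Say that a reduced cycle $T$ \emph{lifts stably} if there is a reduced cycle
$D$, disjoint from $T$, such that $D$ and $T+D$ both lift.

\begin{lem} \label{lem:constants}
If $T$ lifts stably, then there is an integer $n$ such that
$T+x_1+\cdots+x_n$ lifts for all $(x_1,\ldots,x_n) \in X(k)^n$ in a dense
open subset of $X_F^n$.
\end{lem}

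\begin{proof}
Let $D$ be as in the definition.
Choose $a$ so large that $3a \ge \deg T+2\deg D+2$ and the general member
$C$ of $|aH|$ through $T+D$ is smooth.
Put $n=g_a+1$.
The system of curves through $T+D$ has dimension at least $n$, so $n$
general points of a general $C$ are general points of $X$.
For such points, the class of $T'=T+\sum x_i$ on $C$ is general of its
degree, and $T'$ and $D$ satisfy (a) and (b) of Lemma~\ref{lem:subtract}.
These conditions are open, so for general $x_i \in X(k)$ they hold on a
curve $C$ defined over $F$.
Since $T'+D$ and $D$ lift, so does $T'$.
\end{proof}

\begin{lem} \label{lem:group}
If a reduced cycle is an integral combination of reduced cycles which lift
stably, then it lifts stably.
\end{lem}

\begin{proof}
First, if $T$ and $T'$ are disjoint and two of $T$, $T'$, $T+T'$ lift
stably, then so does the third.
Indeed, by Lemma~\ref{lem:constants} the auxiliary cycles can be chosen
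disjoint from each other and from $T+T'$.
This settles the case of the sum.
If $T+T'+D$ and $T'+D'$ lift, with $D$ and $D'$ defined over $k$, then
$T'+D+D'$ is an auxiliary cycle for $T$.

Now suppose
\[ Z+\sum_i T_i=\sum_j T_j'=P_1+\cdots+P_m , \]
where $Z$ is reduced, the $T_i$ and $T_j'$ lift stably, and the $P_a$ are
closed points, possibly repeated.
Each side gives a partition of $\{1,\ldots,m\}$.
By Bertini's theorem, there are reduced cycles $P_a^*$, disjoint from each
other and from all the $P_b$, such that each $P_a+P_a^*$ is a transversal
intersection.
If $T$ is one of $Z$, $T_i$, $T_j'$, let $T^*$ be the sum of the
corresponding $P_a^*$.
Then $T+T^*$ lifts, so $T$ lifts stably if and only if $T^*$ does.
Both sides of
\[ Z^*+\sum_i T_i^*=\sum_j T_j'^* \]
are disjoint unions.
By the first paragraph, $Z^*$ lifts stably, and hence so does $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
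By Lemmas~\ref{lem:moving} and~\ref{lem:group}, the cycle $Z$ lifts stably.
So $Z+x_1+\cdots+x_m$ lifts for some $m$ and general $x_i \in X(k)$.
We remove the $x_i$ one at a time.
As $Z$ is generic, it suffices to prove the following for each $n \ge 4$:
for all $F$-points $(T,x)$ of some dense open $k$-subvariety of
$\Sym^nX \times X$, there is a curve satisfying the hypotheses of
Lemma~\ref{lem:subtract} with $D=x$.

For this it is enough to find a line bundle $L$ whose general member $C$ is
smooth and irreducible of genus $g$, with $L|_C$ non-special and
\[ g \le n \le \dim|L|-2 . \]
Indeed, $n+1$ general points of such a curve are then general points of $X$,
and the class of $T$ on $C$ is general.
Moreover $\deg L|_C=\dim|L|+g-1$, so $L|_C(-T-2x)$ has degree at least
$g-1$.

The bundles $L=aH$ with $a \ge 2$ cover the ranges
$g_a \le n \le g_{a+1}-3$, starting from $g_2=4$.
The remaining values are $n=g_a-2$ and $n=g_a-1$ with $a \ge 3$.
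For these, blow up a $k$-point which lies on no line of $X$, obtaining a del
Pezzo surface of degree $2$ with exceptional curve $e$.
The bundle $L=aH-3e$ is ample and has no base points.
Its general member has genus $g_a-3$, and
$\dim|L|=g_a+3a-7 \ge g_a+1$, as required.
\end{proof}

\section{Parametrizations}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main} for cubic surfaces]
Let $p \in X(k)$, and let $(Z,\xi)$ be the generic point of $W$.
By Proposition~\ref{prop:A0}, the cycle $Z-4p$ is rationally equivalent to
$0$ over the function field $F$ of a rationally connected $k(W)$-variety.
Choose an affine $k$-variety $Y \subset \bbA^n$ with function field $F$.
By Theorems~\ref{thm:fibration} and~\ref{thm:GHS}, the composite
\[ Y \dasharrow W \overset{w}{\dasharrow} X \]
is a rationally connected fibration.

Let $R$ be the local ring of $\bbA^n$ at the generic point of $Y$.
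By Proposition~\ref{prop:lift}, the point $Z \in U(F)$ extends to a point of
$U(R)$.
Since $W \to U$ is the projectivization of a vector bundle, the point
$(Z,\xi) \in W(F)$ extends to a point of $W(R)$.
This is a rational map $\bbA^n \dasharrow W$ extending $Y \dasharrow W$.
Its composite $\varphi$ with $w$ is defined at the generic point of $Y$, and
$Y$ is a pseudo-section.
In particular, $\varphi$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in the remaining cases]
The conclusion depends only on the birational class of $X$.
A del Pezzo surface of degree $d \ge 4$ with a $k$-point has a dense set of
them, and blowing up $d-3$ general ones gives a cubic surface.

Let $X \subset \bbP^N$ be a smooth cubic with $N \ge 4$, and let
$p \in X(k)$.
Project $X$ to $\bbP^{N-3}$ from a general $k$-plane through $p$.
By Bertini's theorem, the generic $3$-space containing this plane cuts out a
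smooth cubic surface over $k(\bbP^{N-3})$.
This surface contains $p$ and has the same function field as $X$.
Spreading out a parametrization of it, together with a pseudo-section, gives
the required map $\bbA^n \times \bbA^{N-3} \dasharrow X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
Shrink the pseudo-section $Y$ so that $\varphi$ is defined on it, and let
$X^\circ$ be a dense open set over which all fibers $Y_x$ are geometrically
integral and rationally connected.
A point $x \in X^\circ(K)$ lifts to $\bbA^n$ over $K(Y_x)$.
In the situation of (a), it lifts over $K$ itself, by
Theorem~\ref{thm:GHS}.
Any two points in the image of $\varphi$ on rational points are
$R$-equivalent.
So both (a) and (b) follow once we know that every $x \in X(K)$ is
$R$-equivalent to a point of $X^\circ(K)$; for (b) one uses the product of
two fibers of $Y$.

The set $\varphi(K^n)$ is dense.
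Choose a general point $d$ in it, and let $y$ be the third point of $X$ on
the line through $x$ and $d$.
Projection from $y$ defines a birational involution $t$ of $X$ which is
regular at $d$ and sends $d$ to $x$.
The values of $t \circ \varphi$ on $K^n$ are $R$-equivalent to $x$ and are
dense, so some of them lie in $X^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
A map with a pseudo-section is dominant, so (b) implies (a).
Assume (a), and let $V_0 \dasharrow X$ be an equivariant map from a faithful
representation.
Put $K=\bbC(V_0)^G$, and let $X'$ be the twist of $X$ by the $G$-extension
$\bbC(V_0)/K$, as in \cite{DR}.
The given map is a $K$-point of $X'$.
If $X$ is a del Pezzo surface, then so is $X'$.
If $X$ is a cubic, then $X'$ lies in a Severi--Brauer variety, which is
split since it has a point; so $X'$ is a cubic hypersurface.

Theorem~\ref{thm:main} gives a map $\bbA^n_K \dasharrow X'$ with a
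pseudo-section.
Extending scalars to $\bbC(V_0)$ turns it into an equivariant map
\[ V_0 \times \bbA^n \dasharrow V_0 \times X \]
with a $G$-stable pseudo-section $Y$, where $G$ acts trivially on $\bbA^n$.
Let $V=V_0 \times \bbA^n$ and compose with the projection to $X$.
By Theorem~\ref{thm:GHS}, $Y$ is a pseudo-section of $V \dasharrow X$.
\end{proof}

\end{document}
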